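\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Polarized Hodge Structures for Smoothings of Normal Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
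\maketitle

\begin{abstract}
Let $X$ be a normal compact threefold that is bimeromorphic to a K\"ahler manifold with $b_1=0$. We prove that every small smoothing of $X$ satisfies the $\ddb$-lemma and that the cup product polarizes its third cohomology. The singularities of $X$ and the base of the deformation are arbitrary. When $b_1>0$, we prove the $\ddb$-lemma and compute the signature under a condition that includes all rational singularities. These results extend C.~Li's theorem on Clemens manifolds. Two examples show the limits of such an extension: the $\ddb$-lemma fails for smoothings of a normal Moishezon threefold of irregularity one, and for smoothings of a Moishezon Calabi-Yau fourfold with two curves of nodes.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $X$ be a connected normal compact complex space of dimension three in Fujiki's class $\mathcal C$, for instance a Moishezon threefold. Its irregularity $q$ is half the first Betti number of a resolution. A deformation of $X$ is a proper flat map $f:\cX\to S$ to any complex space, with a distinguished fibre $X_0=X$. We say that a property holds for \emph{all small smoothings} of $X$ if, for every deformation, it holds for all smooth fibres over some neighbourhood of $0$. The basic example is obtained by contracting disjoint $(-1,-1)$-curves in a projective Calabi-Yau threefold. Its smoothings can have $b_2=0$, and are then known as Clemens manifolds.

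How much of Hodge theory survives on such a smoothing? Friedman \cite{Fri19} proved the $\ddb$-lemma for general Clemens manifolds. Li \cite{Li24} proved it for all small smoothings and showed that the cup product polarizes $H^3$. Chen \cite{Che24} extended both statements to one-parameter smoothings of ordinary double points in any dimension, and also treated a threefold $O_{16}$ singularity. For other one-parameter degenerations there are criteria due to Chen, Lee \cite{Lee24} and Sano \cite{San24}. The most general one, Chen's, deduces the $\ddb$-lemma from the local invariant cycle property of a semistable model. That property can fail when the total space is not K\"ahler, so it has to be verified in each case.

We show that Li's theorem needs no assumption on the singularities beyond normality.

\begin{thm}\label{thm-regular}
If $q=0$, then all small smoothings of $X$ satisfy the $\ddb$-lemma, and their Hodge structures on $H^3$ are polarized by the cup product.
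\end{thm}

When $q>0$, the cup product is indefinite on $H^{2,1}$ already for most K\"ahler threefolds: there are exactly $q$ directions of the wrong sign. We recover this count under the following condition.
\begin{itemize}
\item[\textbf{(R)}] If a prime divisor on a resolution of $X$ maps onto a curve in $X$, then its general fibre is a union of rational curves.
\end{itemize}
Condition (R) holds if $X$ has rational singularities outside a finite set. In particular it holds for canonical and for isolated singularities. Theorem \ref{thm-regular} is the case $q=0$ of the following statement.

\begin{thm}\label{thm-main}
Assume that $q=0$ or that {\rm (R)} holds. Then all small smoothings $X_s$ of $X$ satisfy the $\ddb$-lemma and have $b_1(X_s)=2q$. Moreover, the Hermitian form
\[
\alpha\longmapsto-\ii\int_{X_s}\alpha\wedge\bar\alpha
\]
on $H^{2,1}(X_s)$ is non-degenerate and has exactly $q$ negative eigenvalues.
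\end{thm}

Normality cannot be dropped: take the product of $\bP^1$ with Kodaira's degeneration of Hopf surfaces to a non-normal rational surface (see \cite{Che24}). One might still hope to remove the alternative ``$q=0$ or (R)'', or to allow any dimension when the singularities are canonical. Neither is possible.

\begin{thm}\label{thm-examples}
There are proper flat families over a disc, with $X_0$ normal and Moishezon, and with $X_t$ smooth and $K_{X_t}$ trivial for $t\ne0$, of the following two kinds.
\begin{enumerate}[(i)]
\item $X_0$ is a threefold with $q=1$ and singularities of type $\{y^2=x^3+u^6\}\times\bC$, and $h^{2,0}(X_t)=0<h^{0,2}(X_t)$.
\item $X_0$ is a fourfold, singular along two elliptic curves with singularities of type $\{xy=zw\}\times\bC$, and $X_t$ is simply connected with $b_3(X_t)=9$.
\end{enumerate}
In both cases the $\ddb$-lemma fails on $X_t$ for every $t\neq0$.
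\end{thm}

The proof of Theorem \ref{thm-main} starts, like those of Friedman and Li, from Steenbrink's limiting mixed Hodge structure. The singular set of $X$ has dimension at most one, so it has a K\"ahler neighbourhood, although the K\"ahler class need not extend to $X$. The key observation is that this local class acts on a suitable subquotient of Steenbrink's complex and makes it a polarized Hodge-Lefschetz module. This controls the limit along every disc (Section \ref{sec-disc}). Discs do not by themselves give a full neighbourhood of $0\in S$, since they see only the rational directions in the monodromy cone. In Section \ref{sec-proof} we treat the irrational directions by the asymptotics of fibre integrals, and conclude with a converse to the nilpotent orbit theorem. The examples are constructed in Section \ref{sec-examples}.

\section{The limiting mixed Hodge structure along a disc}\label{sec-disc}

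Cohomology has real coefficients unless the context requires complex ones. The logarithm $N$ of the monodromy is normalized so that the period map satisfies $\Phi(z+1)=e^N\Phi(z)$. On $H^n$, the monodromy weight filtration $W(N)$ is centred at $n$.

A \emph{polarized Lefschetz module} of weight $n$ is a polarized mixed Hodge structure split over $\bR$. Thus it is a sum $A=\bigoplus A_l$ of real Hodge structures of weights $l$, with a $(-1)^n$-symmetric morphism $Q:A\otimes A\to\bR(-n)$ and a real $Q$-skew operator $N$ of type $(-1,-1)$. For each $j\geq 0$, the map $N^j:A_{n+j}\to A_{n-j}$ is bijective and $Q(\cdot,N^j\cdot)$ polarizes $A_{n+j}\cap\ker N^{j+1}$.

\subsection{Steenbrink's complex}

A \emph{polarized Hodge-Lefschetz module} is a finite sum $K=\bigoplus K^m_i$ of real Hodge structures of weights $m+i$ with the following data. There are commuting operators $N:K^m_i\to K^m_{i-2}$ and $L:K^m_i\to K^{m+2}_i$ of types $(-1,-1)$ and $(1,1)$. There is a graded-symmetric pairing $\psi:K^m_i\otimes K^{6-m}_{-i}\to\bR(-3)$ for which both are skew. For $i,j\ge0$ we require:
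\begin{equation}\label{eq-HL}
\begin{gathered}
N^i:K^m_i\to K^m_{-i}\ \text{ and }\ L^j:K^{3-j}\to K^{3+j}\ \text{ are bijective},\\
\psi(\cdot,N^iL^j\cdot)\ \text{ polarizes }\ K^{3-j}_i\cap\ker N^{i+1}\cap\ker L^{j+1}.
\end{gathered}
\end{equation}

\begin{thm}[{Deligne, Saito; see \cite[\S4]{GN90}, \cite[\S11.3]{PS08}}]\label{thm-HL}
Let $d:K^m_i\to K^{m+1}_{i-1}$ be a morphism with $d^2=0$ that commutes with $N$ and $L$ and is self-adjoint up to sign. Then $H(K,d)$ is again a polarized Hodge-Lefschetz module.
\end{thm}

The next theorem collects results of \cite{Ste76,GN90}, see also \cite[Chapter 11]{PS08}. The comparison with the cup product is due to Fujisawa \cite{Fuj14}. No K\"ahler class on the total space is needed; see \cite[\S2]{Che24}.

\begin{thm}\label{thm-St}
Let $\pi:\cY\to\Delta$ be a proper semistable degeneration of threefolds whose central fibre $Y$ has K\"ahler components. Let $Y^{(k)}$ be the disjoint union of their $k$-fold intersections.
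\begin{enumerate}[(i)]
\item The monodromy is unipotent, and the Hodge-de Rham spectral sequence of $Y_t$ degenerates at $E_1$ for small $t\neq0$. The sheaves $R^n\pi_*\Omega^{\ge p}_{\cY/\Delta}(\log Y)$ are subbundles of the canonical extension. Their fibres $F^p$ at $0$, with a filtration $W$, form a mixed Hodge structure $H^n_{\lim}$. The specialization $H^n(Y)\to H^n_{\lim}$ is a morphism.
\item $\Gr^WH^*_{\lim}$ is the cohomology of the complex
\[
K^m_i=\bigoplus_{k\ge0,-i}H^{m-i-2k}(Y^{(i+2k+1)})(-i-k),
\]
whose differential $d$ is a signed sum of restriction and Gysin maps. The operator $N$ is induced by the identifications, up to sign, of equal summands of $K^m_i$ and $K^m_{i-2}$. Specialization is induced by the inclusion of $\ker N\subset K$, which is the Mayer-Vietoris complex of $Y$.
\item A signed sum $\psi$ of the Poincar\'e pairings of the strata induces on $\Gr^W$ the pairing $(-1)^{m(m-1)/2}\int$ of $H^m_{\lim}$ with $H^{6-m}_{\lim}$. The map $d$ is self-adjoint up to sign. The summands belonging to any one stratum satisfy \eqref{eq-HL} when $L$ is a K\"ahler class on that stratum.
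\item If $W=W(N)$ on $H^n_{\lim}$, then the image of $H^n(Y)$ is $\ker N$.
\end{enumerate}
\end{thm}

\subsection{The semistable model}

From now until the end of Section \ref{sec-proof}, $X$ satisfies the hypotheses of Theorem \ref{thm-main}. A manifold in class $\mathcal C$ becomes K\"ahler after finitely many blow-ups with smooth centres \cite{Hir75}. Since $X$ is normal, there is therefore a closed subspace of $X$ of dimension at most one whose blow-up is a K\"ahler manifold. Let $Z\supset\operatorname{Sing}X$ be its support and set $U=X\setminus Z$.

Let $f:\cX\to S$ be a deformation over a polydisc, smooth over a dense Zariski open set $S^*$. We shrink $S$ freely.

There is a Hermitian form $\omega$ on $\cX$ that is closed near $Z$. To see this, pick a smooth point of $Z$ on each curve of $Z$. Take local embedding coordinates $w$ for $\cX$ there, with $w_1$ a coordinate on $Z$. For $c\gg0$, apply $\ii\ddb$ to a regularized maximum of $\log|w_1|^2$ and $|w|^2-c$. The result extends by zero to a closed semipositive form on a thin neighbourhood of $Z$, and is positive near the chosen point. The rest of $Z$ has a Stein neighbourhood \cite{Siu76}, with a strictly plurisubharmonic function $\phi$. Add a small multiple of $\ii\ddb(\chi\phi)$ to the sum of these forms, where $\chi$ cuts off near the chosen points, and extend by a partition of unity. We put $h=[\omega|_Z]\in H^2(Z)$.

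Choose a large compact manifold with boundary $U_0\subset U$ that is a deformation retract of $U$. Since $f$ is a submersion along $U$, there is a smooth embedding $U_0\times S\subset\cX$ over $S$. We may assume that $d\omega$ is supported over a compact subset of the interior of $U_0$. Restriction gives flat maps
\[
\rho:H^n(X_s)\longrightarrow H^n(U_0)=H^n(U),\qquad s\in S^*.
\]

A \emph{test disc} is a holomorphic germ $(\Delta,0)\to(S,0)$ sending $\Delta^*$ into $S^*$. Pull $\cX$ back to a test disc, blow up the subspace chosen above, and apply resolution and semistable reduction \cite{KKMS}. After a finite base change, we get a semistable degeneration $\cY$ that is projective over the pulled-back family and isomorphic to it away from $Z$. Its central fibre is $Y=V\cup E$, where $V$ is a K\"ahler resolution of $X$ and $E$ is the preimage of $Z$. By construction there is a relatively ample class $\eta$ on $\cY$ that is a combination of all components of $E$ with negative coefficients. Let $D_j$ be the irreducible components of $V\cap E$. Then
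\[
V\setminus\textstyle\bigcup_j D_j=U,\qquad \eta|_V=-\sum_j a_j[D_j],\quad a_j>0.
\]
For $k\gg0$, the class $\lambda=\eta+kh\in H^2(E)$ is K\"ahler on every stratum of $Y$ other than $V$. In particular Theorem \ref{thm-St} applies.

Let $G^m\subset H^m(V)$ be the image of the Gysin map $g:\bigoplus_jH^{m-2}(D_j)\to H^m(V)$. Its annihilator is the kernel of $\res:H^{6-m}(V)\to\bigoplus_jH^{6-m}(D_j)$. The following lemma is a variant of Mumford's negativity argument for exceptional curves.

\begin{lem}\label{lem-neg}
For $k\gg0$ the matrix $m_{ij}=\int_{D_i}\lambda\cdot[D_j]$ is negative definite. The form $-\int_V$ polarizes $G^3$. If {\rm (R)} holds, then $\res:G^3\to\bigoplus_jH^3(D_j)$ is bijective.
\end{lem}

\begin{proof}
The matrix is symmetric and $m_{ij}\ge0$ for $i\ne j$. Also $\sum_jm_{ij}a_j=-\int_{D_i}\lambda\eta<0$ for $k\gg0$. Indeed, $\int_{D_i}\eta^2>0$ if $D_i$ maps to a point, and $\int_{D_i}h\eta>0$ otherwise. These properties imply negative definiteness.

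If $q=0$, all of $H^3(V)$ is primitive, so $G^3$ is polarized. Assume (R). For holomorphic $1$-forms $\gamma_j$ on $D_j$, put $x=\sum a_jg(\gamma_j)$. Using $a_j[D_j]=-\eta-\sum_{i\ne j}a_i[D_i]$ we get
\[
-\ii\int_Vx\bar x=\sum_ja_j\int_{D_j}\ii\,\gamma_j\bar\gamma_j\,\eta
+\sum_{i<j}a_ia_j\int_{D_i\cap D_j}\ii\,(\gamma_i-\gamma_j)\ol{(\gamma_i-\gamma_j)}.
\]
By (R) we have $\int_{D_j}\gamma_j\bar\gamma_jh=0$, so $\eta$ may be replaced by $\lambda$. The right side is therefore positive unless all $\gamma_j$ vanish. Hence $G^3$ is polarized and $g$ is injective on $\bigoplus_j H^1(D_j)$. The last assertion follows by duality.
\end{proof}

\subsection{Polarization of the limit}

For $n=2,3$ define a graded subspace $A\subset\Gr^WH^n_{\lim}$ by
\begin{equation}\label{eq-A}
A_l=\Gr^W_lH^n_{\lim}\quad(l\ne n),\qquad A_n=\Gr^W_n(\ker\rho).
\end{equation}
It depends on the test disc only through $W$. On $H^3$ we put $Q=-\int$. We use the same letter for a monodromy invariant form and for the form it induces on $\Gr^{W(N)}$.

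\begin{prop}\label{prop-disc}
Along any test disc the following hold.
\begin{enumerate}[(i)]
\item $W=W(N)$ on $H^n_{\lim}$ for $n=1,2,3$.
\item $\rho$ is bijective on $H^1$, and $b_1(X_t)=2q$.
\item For $n=3$, $(A,N,Q)$ is a polarized Lefschetz module. As a Hodge structure with a bilinear form, $A^\perp$ is isomorphic to $J=(G^3)^\perp\subset H^3(V)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $K=H^*(V)\oplus K'$, where $K'$ collects the other strata. The operator $N$ preserves $K'$ and kills $H^*(V)$. The components of $d$ leaving and entering $H^*(V)$ are $\pm\res$ and $\pm g$. By Lemma \ref{lem-neg}, $J$ splits off as an orthogonal summand with zero differential, say $K=J\oplus K^\circ$. Consider the subcomplexes $K^-\subset K^+\subset K^\circ$ given by
\[
K^-=\ker(\res|_{H^4(V)})\oplus H^{\geq5}(V),\qquad
K^+=K'\oplus G^2\oplus G^3\oplus H^{\ge4}(V).
\]
They are each other's annihilators in $K^\circ$. So $d$, $N$ and $\psi$ descend to
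\[
\hat K=K^+/K^-=K'\oplus G^2\oplus G^3\oplus\bigl(H^4(V)/\ker\res\bigr).
\]

Define $L$ on $\hat K$ as multiplication by $\lambda$ on $K'$, by $L[D_j]=g(\lambda|_{D_j})$ on $G^2$, and as zero on the last two summands. This is well defined because the $[D_j]$ are independent by Lemma \ref{lem-neg}. We check that $L$ commutes with $d$.
\begin{itemize}
\item It commutes with the component $K'\to K'$, since $\lambda$ is a class on $E$.
\item We have $gL=Lg$ on $H^0(D_j)$ by definition. On $H^{>0}(D_j)$ both sides vanish in $\hat K$ for degree reasons.
\item We have $\res L=L\res$ on $G^2$ because $m_{ij}=m_{ji}$. In higher degrees both sides vanish.
\end{itemize}
The operator $L$ is skew, and \eqref{eq-HL} holds on $K'$ by Theorem \ref{thm-St}(iii) and on the other summands by Lemma \ref{lem-neg}. By Theorem \ref{thm-HL}, $\hat H=H(\hat K)$ is a polarized Hodge-Lefschetz module.

We now compare $\hat H$ with $H(K)$. The quotient $K^\circ/K^+$ is $H^0(V)\oplus H^1(V)\oplus H^2(V)/G^2$, and $K^-$ lies in degrees $\ge4$. Since $H^0(K)\to H^0(V)$ is bijective, we get $\hat H^0=0$ and an exact sequence
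\[
0\to\hat H^1\to H^1(K)\to H^1(V)\xrightarrow{\partial_1}\hat H^2\to H^2(K)\to H^2(V)/G^2\xrightarrow{\partial_2}\hat H^3.
\]
The connecting map from $\hat H^3$ to $K^-$ is dual to $\partial_2$. Hence
\[
H^3(K)=J\oplus I^\perp/I,\qquad I=\im\partial_2\subset\hat H^3_{-1}\cap\ker N.
\]

We claim that $\partial_1=0$. This is clear if $q=0$. Under (R), for $x\in H^1(V)$ the element $\lambda\res(x)$ lies in $\res(G^3)$, so it is a coboundary in $\hat K$. Thus $L\partial_1x=0$, and $L$ is injective on $\hat H^2$.

Next we claim that $\hat H^1=0$. The nearby cycle complex $P$ of $\bQ[3]$, for the family over the test disc, is a perverse sheaf on $X$ \cite[\S5.2]{Dim04}. It is constant of rank one on $U$. Its composition factors are therefore one copy of $IC_X$ and perverse sheaves supported on $Z$. The latter have no hypercohomology in degree $-2$, as $\dim Z\le1$. So
\[
\dim\hat H^1+2q=b_1(X_t)=\dim\mathbb H^{-2}(X,P)\le\dim IH^1(X)\le b_1(U)=2q.
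\]
The last equality holds because the $[D_j]$ are independent. This proves the claim. It also shows that $H^1_{\lim}$ is pure of weight one. Since $\partial_1=0$, every class in $H^1(V)=H^1(U)$ extends to $Y$, hence to $\cY$. So $\rho$ is surjective on $H^1$, and (ii) follows.

Since $\hat H^0=\hat H^1=0$, the spaces $\hat H^2$ and $\hat H^3$ are $L$-primitive. They are thus polarized Lefschetz modules. The inclusion $\hat H^2\subset H^2(K)$ has cokernel of weight two, which proves (i) for $n=2$. Write $I=NI'$ with $I'\subset\hat H^3_1$. Then $I'$ is an $N$-primitive Hodge substructure, so $I\oplus I'$ is a non-degenerate submodule. Therefore $I^\perp/I\cong(I\oplus I')^\perp$ is a polarized Lefschetz module. This proves (i) for $n=3$.

It remains to identify $A$. By Poincar\'e duality, $\ker\rho$ is the annihilator of the image of
\[
H^{6-n}_c(U)=H^{6-n}(Y,E)\to H^{6-n}(Y)\to H^{6-n}_{\lim}.
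\]
This is a morphism of mixed Hodge structures, and $\Gr^W_{6-n}H^{6-n}_c(U)=(G^n)^\perp$. By strictness, $A_n$ consists of the classes of cocycles whose component in $H^n(V)$ lies in $G^n$. Hence $A=\hat H^2$ for $n=2$ and $A=I^\perp/I$ for $n=3$.
\end{proof}

For $n=2$ we will need a polarization of $A$ that does not depend on the disc.

\begin{lem}\label{lem-Q}
There is a flat symmetric form $Q$ on $H^2(X_s)$, $s\in S^*$, with the following properties.
\begin{enumerate}[(i)]
\item Along any test disc, $(A,N,Q)$ is a polarized Lefschetz module.
\item If $\sigma_s$ are closed $2$-forms on $X_s$ that are bounded in $C^\infty(U_0)$, then $Q(\sigma_s,\bar\sigma_s)=-\int_{X_s}\sigma_s\wedge\bar\sigma_s\wedge\omega+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Subtract from $\omega$ the form obtained by applying the radial homotopy operator of $S$ to $d\omega$. The result $\tilde\omega$ equals $\omega$ outside $U_0\times S$, and $d\tilde\omega$ is pulled back from $U_0$. Fix a space of closed forms on $U_0$ that maps isomorphically to $H^2(U_0)$. Call a closed $2$-form on $X_s$ \emph{normalized} if its restriction lies in this space. Every class has a normalized representative, and for such representatives we set
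\[
Q(\alpha,\beta)=-\int_{X_s}\alpha\wedge\beta\wedge\tilde\omega.
\]
Two normalized representatives of a class differ by $da$ with $a|_{U_0}$ closed. By Proposition \ref{prop-disc}(ii) we can arrange $a|_{U_0}=0$. So $Q$ is well defined by Stokes' formula. Take a local smooth trivialization of the family that extends $U_0\times S$, and keep $\alpha,\beta$ constant. The $7$-form $\alpha\wedge\beta\wedge d\tilde\omega$ is then pulled back from a fibre, so it vanishes. Hence $Q$ is flat.

For (ii), write $\sigma_s=\alpha+da$ with $\alpha$ normalized and with $\alpha,a$ bounded on $U_0$. By Stokes' formula the error is the integral of a bounded form over $U_0$.

For (i), we show that $kQ$ equals the polarization $\psi(\cdot,L\cdot)$ of $A=\hat H^2$. Both forms are graded and $N$-invariant. By the Lefschetz decomposition it suffices to compare them when one argument $x$ lies in $A_l\cap\ker N$, where $l\le2$. By Theorem \ref{thm-St}(iv) and strictness, $x$ lifts to $W_lH^2(Y)$. If $l\le1$, it lifts further to $W_lH^2(Y,V)$. If $l=2$, the restriction of the lift to $V$ lies in $G^2$. In both cases we obtain $\tilde x\in H^2(Y,U)$. This class is supported on $E$, so $\lambda\tilde x\in H^4(Y)$ is defined.

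The image of $\lambda\tilde x$ in $\hat H^4$ is $Lx$. For $l\le1$, this holds because $\lambda$ acts stratum by stratum on the Mayer-Vietoris complex of $(Y,V)$. For $l=2$, it follows by restricting to the components of $Y$. Since $\eta$ vanishes on $X_t$, the specialization of $\lambda\tilde x$ equals that of $kh\tilde x$. Represent $\tilde x$ by a closed form $\alpha$ on $\cY$ that vanishes on $U_0\times\Delta$. Then $\alpha|_{X_t}$ is normalized, and $\alpha\wedge\tilde\omega$ is closed and represents $h\tilde x$. This gives the required equality.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

By \cite[(5.21)]{DGMS}, the $\ddb$-lemma holds if and only if the Hodge-de Rham spectral sequence degenerates at $E_1$ and the Hodge filtration on each $H^n$ is \emph{pure}, that is, $F^p\oplus\ol{F^{n-p+1}}=H^n$ for all $p$. Given the degeneration, Poincar\'e and Serre duality reduce purity to the cases $n=1,2,3$.

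\subsection{Preparation of the base}\label{sec-prep}

We argue by induction on $\dim S$, the case of a point being classical. We may assume that $S$ is reduced and irreducible and that the general fibre is smooth. By induction we may ignore any nowhere dense analytic subset of $S$. By compactness we may also pull back along a proper surjective generically finite map and work near a point over $0$.

Using resolution, we thus assume that $S$ is a polydisc in $\bC^r$, and that over $S^*=\{s_1\cdots s_r\ne0\}$ the map $f$ is smooth and all sheaves $R^jf_*\Omega^p_{\cX/S}$ are locally free. The Hodge numbers are then constant on $S^*$. We use the \emph{monomial discs}
\[
t\longmapsto(c_1t^{a_1},\dots,c_rt^{a_r}),\qquad a\in\bZ^r_{>0},\ c\in(\bC^*)^r.
\]
Theorem \ref{thm-St}(i) and Proposition \ref{prop-disc}(ii), applied to one of them, give $E_1$-degeneration and $b_1=2q$ over all of $S^*$. The monodromy along every monomial disc is quasi-unipotent, hence so are the $r$ commuting monodromy generators. After a finite base change they are unipotent, with logarithms $N_j$.

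Write $s_j=e^{2\pi\ii z_j}$, $y=\operatorname{Im}z$ and $N_z=\sum z_jN_j$. The period map of $H=H^n$ has the form $\Phi(z)=e^{N_z}\Psi(s)$ with $\Psi$ holomorphic on $S^*$. Laurent expansion gives the following fact.
\begin{itemize}
\item[$(*)$] A holomorphic function on $S^*$ that is bounded near $0$ along every monomial disc extends holomorphically to $S$.
\end{itemize}
A section $\sigma$ of the coherent sheaf $R^nf_*\Omega^{\ge p}_{\cX/S}$ gives a holomorphic map $e^{-N_z}[\sigma]:S^*\to H_\bC$. Along a test disc, $\sigma$ pulls back to a section of the canonical extension. So this map extends to $S$ by $(*)$. Finitely many such maps span $\Psi^p$ over $S^*$, and hence $\Psi$ is meromorphic on $S$.

We resolve its indeterminacy by blow-ups over $S\setminus S^*$. In the new local coordinates, $\Psi$ changes only by a factor $e^{N_\zeta}$ with $\zeta$ holomorphic. We may therefore assume that $\Psi$ is holomorphic on $S$ for $n=1,2,3$. We call such a family \emph{prepared}, and put $F=\Psi(0)$. Griffiths transversality gives
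\begin{equation}\label{eq-trans}
N_j\Psi^p(s)\subset\Psi^{p-1}(s)\quad\text{when }s_j=0.
\end{equation}

For $n=1$, Proposition \ref{prop-disc} shows that all $N_j$ vanish and that $F$ is pure. So $\Phi$ is pure near $0$. From now on $n$ is $2$ or $3$.

\subsection{The monodromy cone}

Choose $a\in\bZ^r_{>0}$ so that every power of $N=N_a$ has the largest rank possible among the $N_y$, $y\in\bR^r$. Put $W=W(N)$ and define $A$ by \eqref{eq-A}. By Section \ref{sec-disc}, $(W,F)$ is a mixed Hodge structure and $(A,N,Q)$ is polarized. In particular $\Gr^WH=A\oplus A^\perp$ with $A^\perp\subset\Gr^W_nH$.

For polarized variations the next lemma is part of a theorem of Cattani and Kaplan \cite{CK82}. Here we do not yet know that $\Phi$ is pure.

\begin{lem}\label{lem-weight}
$N_jW_l\subset W_{l-2}$ for all $j$ and $l$.
\end{lem}

\begin{proof}
For small $\epsilon$, the nilpotent operator $N+\epsilon N_j$ is conjugate to $N$ by the choice of $a$. So $N_j\in\im\ad N\cap\ker\ad N$, which gives $N_jW_l\subset W_{l-1}$. We must show that the induced operator $M$ of degree $-1$ on $\Gr^WH$ vanishes.

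Identify $H$ with $\Gr^WH$ by a grading $\Xi$ with $[\Xi,N]=-2N$. Then
\[
N+\epsilon M=\lim_{c\to\infty}c^2\,c^{\Xi}(N+\epsilon c^{-1}N_j)c^{-\Xi}.
\]
The ranks of its powers are thus at most those of $N$. So it is conjugate to $N$ for small $\epsilon$. Since $\rho N_j=0$, the operator $M$ takes values in $A$. It is $Q$-skew, so it preserves $A^\perp$ and hence kills it. We may therefore restrict $N$ and $M$ to $A$.

The skew endomorphisms of $A$ form a Lefschetz module of weight $0$ under $\ad N$, polarized by the trace form up to sign. The element $M$ is real and commutes with $N$. By \eqref{eq-trans} it has only components of types $(-1,0)$ and $(0,-1)$. Hence $M=[B,N]$ for a real primitive $B$ with components of types $(1,0)$ and $(0,1)$. The curve
\[
e^{-\epsilon B}(N+\epsilon M)e^{\epsilon B}=N-\tfrac12\epsilon^2[B,M]+O(\epsilon^3)
\]
lies in the conjugacy class of $N$, so $[B,M]\in\im\ad N$. Let $\Theta$ act on $A^{p,p'}$ by $\ii(p-p')$. It commutes with $N$, and $[\Theta,B]=CB$, where $C$ is the Weil operator. Therefore
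\[
0=\tr(\Theta[B,M])=\tr(CB\cdot[B,N]).
\]
The right side is a definite form in $B$. So $B=0$ and $M=0$.
\end{proof}

The $N_j$ are thus morphisms of type $(-1,-1)$ of $(W,F)$. The set
\[
\Sigma=\{y\in\bR^r_{>0}:W(N_y)\ne W\}
\]
is cut out by a homogeneous polynomial that does not vanish at $a$. For $y\in\bR^r_{>0}\setminus\Sigma$ the module $(A,N_y,Q)$ is polarized. For rational $y$ this follows from Section \ref{sec-disc}. For other $y$ it follows by continuity, since the forms involved are non-degenerate off $\Sigma$.

The proof of the next lemma uses the logarithmic asymptotics of volume forms, in the spirit of \cite{BJ17}.

\begin{lem}\label{lem-irrational}
If the coordinates of $y_0\in\bR^r_{>0}$ are linearly independent over $\bQ$, then $y_0\notin\Sigma$.
\end{lem}

\begin{proof}
We must show that $N_{y_0}^l$ is injective on $\Gr^W_{n+l}H$ for $l\geq1$. Up to conjugation, the Hodge types that occur there are $(n,l)$ and, when $n=3$, also $(2,2)$.

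\emph{Type $(n,l)$.} Let $v\in F^n\cap W_{n+l}$ represent a non-zero class. This class is primitive for reasons of type. So the polynomial
\[
P(y)=\frac{2^l}{l!}\,\ii^{n-l}Q(v,N_y^l\bar v)
\]
is positive on $\bR^r_{>0}\setminus\Sigma$. It suffices to prove $P(y_0)>0$.

Extend $v$ to a holomorphic section $u$ of $\Psi^n$. Let $\sigma_s$ be the holomorphic $n$-form on $X_s$ with class $e^{N_z}u(s)$. By Section \ref{sec-prep}, $\sigma$ is a combination of sections of $f_*\Omega^n_{\cX/S}$ with meromorphic coefficients. Along a test disc it extends as a logarithmic form, by Theorem \ref{thm-St}(i). Applying $(*)$ in local product coordinates shows that $\sigma$ is holomorphic near $U_0\subset\cX$. Using Lemma \ref{lem-Q}(ii) when $n=2$, we get
\[
\|\sigma_s\|^2:=\ii^{n^2}\!\int_{X_s}\sigma_s\wedge\bar\sigma_s\wedge\omega^{3-n}
=\ii^nQ\bigl(u,e^{-2\ii N_y}\bar u\bigr)+O(1).
\]
Consider the measure
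\[
\nu=\ii^{n^2}\sigma\wedge\bar\sigma\wedge\omega^{3-n}\wedge\prod_j\frac{\ii\,ds_j\wedge d\bar s_j}{|s_j|^2}
\]
on $\cX$. Over a slightly smaller polydisc, $\nu\{|y|\le R\}$ is finite and grows at most polynomially in $R$. For a small ball $B$ centred at $y_0$,
\begin{equation}\label{eq-mass}
\nu\{y\in RB\}\sim c\,R^{l+r}\int_BP\qquad(R\to\infty),
\end{equation}
where $c>0$ is independent of $B$. Note that $\int_BP>0$.

We compute the same mass in a second way. Locally on $\cX$, the form $\omega$ is comparable to a Euclidean form. So $\nu$ is comparable to a finite sum of squared moduli of meromorphic forms of top degree. By resolution and compactness, the preimage of a neighbourhood of $0$ is covered by finitely many generically injective polydisc charts with the following property. In logarithmic polar coordinates $(\xi,\theta)$, with $\xi\in\bR^{3+r}_{\ge0}$,
\[
\nu\asymp e^{-b\cdot\xi}\,d\xi\,d\theta,\qquad y=\Lambda\xi+O(1),
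\]
where $\Lambda$ is a matrix of non-negative integers. Polynomial growth forces $b_j\ge0$ for all $j$. Let $\Lambda'$ consist of the $d$ columns of $\Lambda$ with $b_j=0$. These columns are non-zero, because $\nu\{|y|\le R\}$ is finite.

The cone $\Lambda'\bR^d_{\ge0}$ is rational, and $y_0$ lies on no rational hyperplane. So $y_0$ is either outside this cone or in its interior in $\bR^r$. In the first case the chart contributes an exponentially small mass to $\{y\in RB\}$. In the second case, the push-forward of Lebesgue measure under $\Lambda'$ has a continuous positive density near $y_0$. Rescale the $d$ variables by $R$ and apply dominated convergence. For large $R$, the contribution then lies between $C^{-1}R^d|B|$ and $CR^d|B|$, with $C$ independent of the small ball $B$.

By \eqref{eq-mass}, the second case occurs, and the largest $d$ for which it occurs is $l+r$. Hence $\int_BP\ge c'|B|$ with $c'>0$ independent of $B$. Shrinking $B$ gives $P(y_0)>0$.

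\emph{Type $(2,2)$, $n=3$.} Put $N^{(\epsilon)}=N_{y_0}+\epsilon N$. It polarizes $A$ for small $\epsilon\ne0$ of either sign. On the space $T$ of real $(2,2)$-classes, consider the symmetric form $b_\epsilon(u,u')=Q(u,N^{(\epsilon)}u')$. It is positive on the primitive part of $T$. The orthogonal projection onto that part is
\[
p_\epsilon=1-N^{(\epsilon)}\bigl((N^{(\epsilon)})^3|_{\Gr_6^W}\bigr)^{-1}(N^{(\epsilon)})^2.
\]
By the first part of the proof, the inverse stays bounded as $\epsilon\to0$.

Suppose $x\in T$ and $N_{y_0}x=0$. Then $x_\epsilon=p_\epsilon x=x+O(\epsilon^2)$, and
\[
0\le b_\epsilon(x_\epsilon,x_\epsilon)=b_\epsilon(x_\epsilon,x)=\epsilon\,Q(x,Nx)+O(|\epsilon|^3).
\]
Both signs of $\epsilon$ are allowed, so $Q(x,Nx)=0$. For any $u\in T$, the Cauchy-Schwarz inequality now gives
\[
\epsilon\,Q(u,Nx)+O(\epsilon^2)=b_\epsilon(u,x_\epsilon)=b_\epsilon(p_\epsilon u,x_\epsilon)=O(|\epsilon|^{3/2}).
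\]
Hence $Nx=0$, and so $x=0$.
\end{proof}

\subsection{A converse to the nilpotent orbit theorem}

Let $F$ be a flag in $H_\bC$ and let $N_1,\dots,N_r$ be commuting real operators. We call these data \emph{admissible} if there is a real filtration $W$ such that:
\begin{itemize}
\item $(W,F)$ is a mixed Hodge structure and the $N_j$ are morphisms of type $(-1,-1)$;
\item one fixed form makes $(\Gr^WH,N_y)$ a polarized Lefschetz module of weight $n$ for all $y\in\bR^r_{>0}$.
\end{itemize}
For $r=0$ this means that $F$ is pure. We use three standard facts.
\begin{enumerate}[(a)]
\item A real mixed Hodge structure can be written canonically as $F=e^{\ii\delta}\tilde F$ with $(W,\tilde F)$ split over $\bR$. The operator $\delta$ is real, lowers $W$ by at least two, commutes with morphisms of type $(-1,-1)$, and depends continuously on $F$ \cite[(2.20)]{CKS86}.
\item If $\tilde F$ is the Hodge filtration of a polarized Lefschetz module, then $e^{\ii N}\tilde F$ is a polarized pure Hodge structure \cite[(3.12)]{CKS86}.
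\item A polarized nilpotent orbit gives admissible data \cite{Sch73,CK82}.
\end{enumerate}

When $H$ itself is polarized, the next lemma is due to Cattani and Kaplan \cite{CK89}. For $r=1$ see \cite{Che24}. The use of sequences and successive scales follows \cite{CDK95}.

\begin{lem}\label{lem-converse}
Let $\Psi$ be a holomorphic map from a polydisc to a flag manifold that satisfies \eqref{eq-trans}. If $(\Psi(0);N_1,\dots,N_r)$ is admissible, then $e^{N_z}\Psi(s)$ is pure for all small $s\in S^*$.
\end{lem}

\begin{proof}
We prove the following claim by induction on $r$. Let $(F;N_1,\dots,N_r)$ be admissible. Consider sequences of numbers $y_1\ge\dots\ge y_r\to\infty$ and of flags $F_0,\dots,F_r\to F$ such that
\begin{equation}\label{eq-seq}
N_iF_j^p\subset F_j^{p-1}\ \ (i\le j),\qquad
\operatorname{dist}(F_{j-1},F_j)=O(y_j^{-M})\ \text{ for every }M.
\end{equation}
Then $e^{\ii N_y}F_0$ is pure along a subsequence.

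The claim implies the lemma. Indeed, given a sequence of counterexamples $s\to0$, we reorder the coordinates and take $F_j=\Psi(0,\dots,0,s_{j+1},\dots,s_r)$. The real operator $e^{N_{\operatorname{Re}z}}$ does not affect purity.

For $r=0$ the claim holds because purity is an open condition. Let $r\geq1$. Using Deligne's bigrading for $(W,F)$, write $F_r=e^\xi F$ with $\xi\to0$ in $\bigoplus_{p<0}\End(H)^{p,*}$. By \eqref{eq-seq}, the operator $e^{-\xi}N_je^\xi-N_j$ lies in $F^{-1}\End(H)$. It also lies in $\bigoplus_{p\le-2}\End(H)^{p,*}$, so it vanishes. Thus $e^\xi$ commutes with the $N_j$ and preserves $W$. Hence $(W,F_r)$ is eventually a mixed Hodge structure.

Write $F_r=e^{\ii\delta}\tilde F_r$ as in (a). Then $\delta$ is bounded and $\tilde F_r\to\tilde F$. Let $\Xi$ be the real weight grading of $(W,\tilde F_r)$, centred at $n$, and put $\Gamma=y_r^{\Xi/2}$. Then
\[
\Gamma N_j\Gamma^{-1}=N_j/y_r,\qquad \Gamma F_r\to\tilde F.
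\]
The operator $\Gamma$ distorts distances by at most a fixed power of $y_r$. So $\Gamma F_j\to\tilde F$ for all $j$.

Along a subsequence there is $r'<r$ such that $y_j'=y_j/y_r$ tends to $\infty$ for $j\le r'$ and to some $c_j\ge1$ for $j>r'$. Put
\[
F_j'=\exp\Bigl(\ii\sum_{l>r'}y_l'N_l\Bigr)\Gamma F_j\quad(0\le j\le r'),\qquad
F'=\exp\Bigl(\ii\sum_{l>r'}c_lN_l\Bigr)\tilde F.
\]
Then $F'_j\to F'$, and \eqref{eq-seq} holds for the primed data. The splitting $\tilde F$ identifies $H$ with $\Gr^WH$, compatibly with the $N_j$. So $(F';N_1,\dots,N_{r'})$ is a polarized nilpotent orbit by (b), and is admissible by (c). By induction,
\[
\exp\Bigl(\ii\sum_{j\le r'}y_j'N_j\Bigr)F_0'=\Gamma e^{\ii N_y}F_0
\]
is pure along a subsequence. Since $\Gamma$ is real, the claim follows.
\end{proof}

\subsection{End of the proof}

Suppose first that $\Sigma=\emptyset$. The space $A^\perp\subset\Gr_n^WH$ is stable under the $N_j$, so they kill it. Hence $\Gr^W_nH\cap\bigcap_j\ker N_j$ contains a real Hodge substructure complementary to $A$. Polarize this complement arbitrarily and use $Q$ on $A$. This shows that $(F;N_1,\dots,N_r)$ is admissible, and Lemma \ref{lem-converse} gives purity.

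In general we use a second induction, on the rank $e$ of the map $y\mapsto N_y$. If $e=0$, then $\Sigma=\emptyset$. The set $\Sigma$ is a finite union of connected real analytic manifolds. By Lemma \ref{lem-irrational} and Baire's theorem, each of them lies in a rational hyperplane. Moreover, $\Sigma$ is a union of fibres of $y\mapsto N_y$ on $\bR^r_{>0}$, and these fibres are convex. So $\Sigma$ is covered by finitely many rational hyperplanes that contain the kernel of this map.

Choose a regular subdivision of $\bR^r_{\ge0}$ compatible with these hyperplanes, and pull the family back to the corresponding toric modification of $S$. A point over $0$ lies on the orbit of a cone $\tau$ whose relative interior is in $\bR^r_{>0}$. Near this point the family is again prepared. Its monodromy logarithms are the $N_b$ for the generators $b$ of $\tau$, together with zeros. Its limit filtration is $e^{N_\zeta}F$ for some $\zeta\in\bC^r$, which induces the same Hodge structure on $\Gr^WH$.

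If the relative interior of $\tau$ misses $\Sigma$, these data are admissible as above. Otherwise $\tau$ lies in one of the hyperplanes, and $e$ has dropped. This proves purity, and hence the $\ddb$-lemma, for all small smoothings.

It remains to compute the signature for a prepared family. The Hermitian form on $H^{2,1}$ is non-degenerate by Poincar\'e duality and the Hodge decomposition. Since $S^*$ is connected, its signature is constant. We compute it at $z=\ii Ra$ as $R\to\infty$. Let $\Xi$ be the grading of $(W,\tilde F)$, centred at $3$. Then
\[
R^{\Xi/2}\Phi(\ii Ra)\longrightarrow e^{\ii N}\tilde F,
\]
and $Q(R^{-\Xi/2}\cdot,R^{-\Xi/2}\cdot)$ tends to the induced form on $\Gr^WH=A\oplus J$. By (b), the limit Hodge structure is polarized on $A$. On the K\"ahler threefold $V$, the form $-\ii\int\alpha\wedge\bar\alpha$ has exactly $q$ negative eigenvalues on $H^{2,1}$, by the Lefschetz decomposition. Since $H^3(V)=G^3\oplus J$ and $G^3$ is polarized, it has exactly $q$ on $J^{2,1}$. This completes the proof. \qed

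\section{Proof of Theorem \ref{thm-examples}}\label{sec-examples}

Both examples are obtained by regluing an elliptic fibration by translations, as in Kodaira's theory of elliptic surfaces. The translations are chosen so that the regluing is bimeromorphically trivial at $t=0$.

\subsection{The threefold}

Let $M_t\to\bP^1$ be the Weierstrass surface
\[
y^2=x^3+(u^6-t)(u^6-1).
\]
For small $t\ne0$ it is a smooth K3 surface. The surface $M_0$ is normal and rational, with one singular point, of type $y^2=x^3+u^6$. On the annulus $\frac13<|u|<\frac12$ we can write $(u^6-t)(u^6-1)=c^6$ with $c(u,t)$ holomorphic, and $c(u,0)/u$ is a unit on $|u|<\frac12$. Let $T$ be the elliptic curve $y^2=x^3+1$. The map $p=(x/c^2,y/c^3)\in T$ trivializes $M_t$ over the annulus.

Let $M_t^-$ and $M_t^+$ be the parts of $M_t$ over $|u|<\frac12$ and $|u|>\frac13$. Define $X_t$ by gluing $M_t^-\times T$ to $M_t^+\times T$ through
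\[
(p,u,z)\longmapsto(p+z,u,z).
\]
These spaces form a proper flat family with the stated singularities. The surface $M_0^-$ is bimeromorphic to $T\times\{|u|<\frac12\}$, so at $t=0$ the gluing map extends bimeromorphically over $M_0^-\times T$. Hence $X_0$ is bimeromorphic to $M_0\times T$. It is therefore Moishezon with $q=1$.

Let $t\neq0$. Over the annulus, the $2$-form of $M_t$ is $c^{-1}dp\wedge du$. Its product with $dz$ is preserved by the gluing, so $K_{X_t}$ is trivial. Serre duality and the fibration $X_t\to T$ give $h^{0,2}=h^{0,1}\ge1$.

A holomorphic $2$-form on $X_t$ equals $\alpha_\pm+\beta_\pm\wedge dz$ on the two pieces, where $\alpha_\pm,\beta_\pm$ are holomorphic forms on $M_t^\pm$. The gluing shows that the $\alpha_\pm$ define a global form on $M_t$, say $\kappa c^{-1}dp\wedge du$ with $\kappa\in\bC$. It also shows that $\beta_+-\beta_-=\kappa\,du/c$. On the zero section, the forms $\beta_\pm$ extend over discs. So $\kappa\oint du/c=0$. The integral is non-zero for $t=0$, hence for small $t$. Thus $\kappa=0$, and the $\beta_\pm$ define a holomorphic $1$-form on a K3 surface, which must vanish. This proves $h^{2,0}(X_t)=0$.

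\subsection{The fourfold}

We twist a fibre product of the kind studied by Schoen \cite{Sch88}.

\emph{Construction.} Let $P_1,\dots,P_4\subset\bP^3$ be general quadrics. Blow up the curves $P_1\cap P_3$, $P_1\cap P_4$, $P_2\cap P_3$, $P_2\cap P_4$ in this order, taking strict transforms. Call the result $B$, the exceptional divisors $E_{ij}$, and the strict transforms of the quadrics $S_i$. The four centres are elliptic curves, so $b_3(B)=8$. The pencil spanned by $P_1+P_2$ and $P_3+P_4$ becomes an anticanonical fibration $g:B\to\bP^1$ with
\[
g^{-1}(0)=S_1+S_2,\qquad g^{-1}(\infty)=S_3+S_4.
\]
Every other member of the pencil is smooth along its ample section by $P_1$. It therefore has isolated singularities, so the other fibres of $g$ are reduced and irreducible.

Put $Z_0=S_1\cap S_2$ and $Z_\infty=S_3\cap S_4$. The divisor $E_{14}$ meets $Z_0$ but not $Z_\infty$, and $E_{23}$ meets $Z_\infty$ but not $Z_0$. So the classes of these two elliptic curves are independent in $H^4(B)$.

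Let $e:G\to\bP^1$ be a rational elliptic surface with a section and twelve nodal fibres. Choose the coordinate so that $0$ and $\infty$ are critical values of $e$, and no other critical value is shared with $g$. Put $\phi_t(x)=(x+t)/(1+tx)$, and let $W_t$ be the fibre product of $\phi_t\circ g$ and $e$. It is projective, with trivial canonical sheaf by adjunction, and it is smooth for small $t\ne0$. The variety $W_0$ has singularities $\{xy=zw\}\times\bC$ along copies of $Z_0$ and $Z_\infty$, and no others.

Near a nodal fibre, $G$ is the Tate curve. This is the quotient by $\bZ$ of the union of the charts $\{x_ky_k=\tau\}$, glued by $x_{k+1}=1/y_k$. The group $\bC^*$ acts along the fibres by $(x_k,y_k)\mapsto(cx_k,y_k/c)$. Cover $S_1\cup S_3$ by small open subsets of $B$ with local equations $z_\alpha$, and add the open set $B\setminus(S_1\cup S_3)$ with equation $1$. Reglue $W_t\to B$ by the action of the cocycle $z_\alpha/z_\beta$. This gives a proper flat family of fibrations $\pi:X_t\to B$. Each is isomorphic to $W_t$ locally over $B$, and globally over $B\setminus(S_1\cup S_3)$. Translations preserve the volume form, so $K_{X_t}$ is trivial.

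\emph{$X_0$ is Moishezon.} Locally, the comparison with $W_0$ is the action of $z=z_\alpha$. At $t=0$ we have $\tau=zw$ with $w$ holomorphic. The image of $(x_k,y_k)$ is $(zx_k,\,y_k/z)$ in chart $k$, or $(z/y_k,\,wy_k)$ in chart $k+1$. So the map is holomorphic on the blow-up of the ideal $(y_k,z)$. Hence $X_0$ is bimeromorphic to $W_0$.

\emph{$X_t$ is simply connected for $t\ne0$.} The fibres of $\pi$ are reduced irreducible curves and $\pi_1(B)=1$. So $\pi_1(X_t)$ is generated by a smooth fibre. A general ruling of $E_{13}$ is a section of $g$. Take a topological disc in it that contains the twelve points with nodal fibres and avoids the points over $0$ and $\infty$. Over this disc $X_t$ agrees with $G$, and the vanishing cycles of $G$ kill the fundamental group of the fibre.

\emph{The third Betti number.} Translations act trivially on the cohomology of the fibres. Therefore
\[
R^0\pi_*\bQ=R^2\pi_*\bQ=\bQ,\qquad R^1\pi_*\bQ=g^*\Lambda,\qquad\text{where }\Lambda=\phi_t^*R^1e_*\bQ.
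\]
We first compute $H^2(B,g^*\Lambda)$. We have $H^2(\bP^1,\Lambda)=0$, and $R^1g_*\bQ$ has finite support. So this group injects into $H^0(\bP^1,\Lambda\otimes R^2g_*\bQ)$. The singular points of $\Lambda$ lie in a topological disc over which $g$ is smooth, and $\Lambda$ has no monodromy invariants. Hence every such section has finite support.

The general fibre of $g$ has $b_1=0$. By the Wang sequence, the sections of $R^2g_*\bQ$ supported at a point are spanned by the components of that fibre. This gives one dimension at each of $0$ and $\infty$, and none elsewhere. Consequently the Gysin maps give an isomorphism
\[
H^0(S_1,g^*\Lambda)\oplus H^0(S_3,g^*\Lambda)\cong H^2(B,g^*\Lambda)\cong\bQ^4.
\]

Now consider the Leray spectral sequence of $\pi$ in total degree three. The term $E_2^{1,2}=H^1(B)$ vanishes. The term $E_2^{3,0}=H^3(B)$ survives. Indeed, it injects into $H^3(B\setminus(S_1\cup S_3))$ because the $S_i$ are rational, and $\pi$ has a section over that open set.

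Over $S_1$, the map $\pi$ is the principal $\bC^*/\tau^\bZ$-bundle associated with $\cO(\pm S_1)|_{S_1}=\cO_{S_1}(\mp Z_0)$. Topologically it is the product of a circle with a circle bundle of Euler class $\pm[Z_0]\ne0$. In its Leray spectral sequence, $d_2$ is non-zero on $E_2^{0,2}$ and maps $E_2^{0,1}$ onto $\bQ[Z_0]$. The same holds over $S_3$ with $Z_\infty$. Restriction to $S_1$ shows that $d_2:E_2^{0,2}\to E_2^{2,1}$ has rank one for $\pi$.

Since $\pi$ is a smooth fibre bundle near $S_1\cup S_3$, the Gysin maps commute with $d_2$. So $d_2:E_2^{2,1}\to H^4(B)$ has image $\bQ[Z_0]\oplus\bQ[Z_\infty]$, of rank two. Altogether,
\[
b_3(X_t)=8+(4-1-2)=9.
\]
An odd $b_3$ is incompatible with the $\ddb$-lemma. \qed

\medskip
Taking products with projective manifolds, we see that the $\ddb$-lemma can fail for small smoothings of Moishezon varieties with terminal hypersurface singularities in every dimension at least four.

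\end{document}
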